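\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{question*}{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Fatou--Bieberbach domains in $\C^2$ omit at most one line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there is no injective holomorphic map from $\C^2$ to $\C^*\times\C^*$. This answers a question of Rosay and Rudin. Given such a map, we use shears to pass to a coordinate of minimal growth and study the sections of this coordinate. Their lattice translates are omitted by the lifted map and force it into a normal form. The normal form is then excluded by means of a pseudoholomorphic torus.
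\end{abstract}
\maketitle

\section{Introduction}
A Fatou--Bieberbach domain is a proper subdomain of $\C^2$ that is biholomorphic to $\C^2$. By Picard's theorem it cannot omit two parallel lines. Kodaira found one that omits a line, and Nishimura found one that omits a neighborhood of a line, see \cite{Ni1}. The remaining case was raised by Rosay and Rudin in 1988. It appears again in \cite{RR2} and as Problem 4.3 in the survey \cite{FK}.

\begin{question*}[\cite{RR1}]
Is there a Fatou--Bieberbach domain in $\C^*\times\C^*$?
\end{question*}

Nishimura \cite{Ni2} determined the injective maps with constant Jacobian that send each axis into itself. Vivas \cite{Vi1} showed, under a conjecture on automorphisms, that a natural construction by parabolic basins cannot give an example. In \cite{Vi2} she constructed a domain that omits one axis and an entire curve tangent to the other axis to high order. Information on automorphisms does not suffice to decide the question, since Fatou--Bieberbach domains need not be Runge \cite{Wo}. Nor is there a Koebe type bound for Jacobians: the map $(\zeta,u)\mapsto(\zeta,i\zeta+u)$ embeds the tube $\C\times\{|u|<1/2\}$ into $\C^2/\Z^2\cong\C^*\times\C^*$.

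Our argument resembles Leuenberger's classification of complete vector fields on Danielewski surfaces \cite{Le}, which builds on Brunella \cite{Br}. There a function is brought to a normal form by passing to a minimal completion and looking at its sections at the boundary. A flow must avoid these sections, and this determines it along the fibers. A transcendental map has no completion, so the results of \cite{Le} do not apply, but there is an analogy. Minimal growth replaces the minimal completion, shears replace the modifications of the boundary, and lattice translates of curves in the image replace the sections at the boundary.

Section 2 collects tools from function theory and constructs a torus that is holomorphic outside a compact part of the image. In Section 3 we find a coordinate of minimal growth with an almost linear section. In Section 4 we compare the map with the tube above and obtain a section of logarithmic type. Section 5 shows that this section and the torus cannot coexist, which gives the following.

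\begin{maintheorem*}
There is no injective holomorphic map $\C^2\to\C^*\times\C^*$. Hence the complement of a Fatou--Bieberbach domain in $\C^2$ contains at most one complex line.
\end{maintheorem*}

Nothing is assumed about the Jacobian, the growth or the Runge property, and Kodaira's example shows that the bound is sharp. By lifting, the theorem extends to every surface covered by $\C^*\times\C^*$, such as the product of $\C^*$ with an elliptic curve. It also shows that $\C\times\C^*$ is not biholomorphic to a domain in $\C^*\times\C^*$.

Several ingredients are adapted from elsewhere. Counting pseudoholomorphic curves \cite{Gr} over the twistor sphere of a torus is an idea of Bryan and Leung \cite{BL}. The rescalings are of the kind introduced by Wiman and Valiron \cite{Ha} and by Zalcman \cite{Za}. The reduction by shears imitates the degree reduction in Jung's theorem.

\section{Growth, models and a torus}
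Most objects below depend on an index $n\to\infty$, which we suppress. \emph{Fixed} means independent of $n$, and convergence of functions is locally uniform. We write $a\lesssim b$ for $a=O(b)$ and $a\ll b$ for $a=o(b)$, and we pass to subsequences freely. A limit relation that holds for every fixed value of a parameter also holds if the parameter tends to infinity (or to zero) slowly enough. This diagonal argument is what the word \emph{slowly} refers to.

\subsection{Growth and omitted values}
Let $B(t)\subset\C^2$ be the closed ball of radius $e^t$ around $0$. For a nonconstant holomorphic $\varphi$ with $\varphi(0)=0$ put $M_\varphi(t)=\max_{B(t)}|\varphi|$. The function $\log M_\varphi$ is convex, and its left derivative $\nu_\varphi(t)$ is at least $1$. Put $D\varphi(q)=\frac{d}{d\tau}\varphi(e^\tau q)|_{\tau=0}$. At a point $q$ where $M_\varphi(t)$ is attained,
\begin{equation}\label{radial}
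|D\varphi(q)|\geq\nu_\varphi(t)M_\varphi(t).
\end{equation}

\begin{lemma}\label{wv}
Suppose that $\nu_\varphi(t+x/\nu)/\nu\to1$ for every fixed $x\in\R$. Then there are points $q$ with $|q|=e^t$ and $\varphi(e^{\tau/\nu}q)/M_\varphi(t)\to e^\tau$ on $\C$. Hence there are holomorphic maps $\sigma(g)=e^{(g+o(1))/\nu}q$, on discs that exhaust $\C$, with $\varphi(\sigma(g))=M_\varphi(t)e^g$.
\end{lemma}
\begin{proof}
Take a maximum point $q$. Any limit is bounded by $|e^\tau|$ with equality at $0$, so it is $e^{\tau+i\theta}$. Replace $q$ by $e^{-i\theta/\nu}q$.
\end{proof}

We use two classical theorems. The first is Landau's inequality \cite[Chapter 1]{Ah}: if a holomorphic function $Y$ omits $0$ and $1$ on a disc of radius $d$, then $|Y'|\leq C|Y|(1+|\log|Y||)/d$ at the center. Thus $\log(1+|\log|Y||)$ is Lipschitz for the hyperbolic metric. We call this \emph{Schottky's theorem}, and apply it on balls by restricting to lines. If $\chi$ omits $\Z$, then $Y=e^{2\pi i\chi}$ gives
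\begin{equation}\label{landau}
|\chi'|\leq C(1+|\im\chi|)/d.
\end{equation}
The second is the \emph{islands theorem} of Ahlfors \cite{Be}. Given three discs in $\C$ with disjoint closures, the holomorphic functions on the unit disc that have an inverse branch on none of them form a normal family.

A \emph{trigonometric polynomial} is a Laurent polynomial in $e^{2\pi i\zeta}$.

\begin{lemma}\label{cousin}
Let $v$ be holomorphic on a rectangle with sides parallel to the axes and of lengths between $10$ and $N$. Let $\theta>0$ and $|v(\zeta+1)-v(\zeta)|\leq\theta$. Then there is a trigonometric polynomial $P$ with $|v-P|\leq CN\theta$ at distance at least $2$ from the boundary.
\end{lemma}
\begin{proof}
Glue the integer translates of a vertical strip of width $2$ by a periodic partition of unity. This gives a smooth periodic $\tilde v$ with $\tilde v-v=O(N\theta)$ and $\bar\partial\tilde v=O(\theta)$. Convolution with $\cot\pi\zeta$ on $\C/\Z$ gives a correction of size $O(N\theta)$ that makes $\tilde v$ holomorphic. Now truncate the Fourier series.
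\end{proof}

\begin{lemma}\label{difference}
Let $h$ be holomorphic on $|\zeta|<d$, where $d\geq100$. Suppose that $c_k(\zeta)=h(\zeta+k)-h(\zeta)$ omits $\Z$ for all integers $k\geq1$. Then $c=c_1$ satisfies
\[|c'(0)|\leq C\bigl(|\im c(0)|+1/d\bigr)/d.\]
\end{lemma}
\begin{proof}
By \eqref{landau} we may assume $|\im c(0)|\leq1$. Then $c'=O(1/d)$ and $c''=O(1/d^2)$ on $|\zeta|\leq3d/4$. Put $\beta=\re c(0)$ and $\psi(x)=d\cdot(c(xd)-\beta)$. For $|x|\leq1/4$ and $0<s\leq1/4$ put $\Psi_s(x)=\int_x^{x+s}\psi$ and $k=\lceil sd\rceil$. Comparing the sum $c_k(\zeta)=\sum_{j=0}^{k-1}c(\zeta+j)$ with an integral gives
\[c_k(xd)=k\beta+\Psi_s(x)+O(1),\qquad d\cdot c_k'(xd)=\Psi_s'(x)+O(1).\]
So \eqref{landau} yields
\[|\psi(x+s)-\psi(x)|=|\Psi_s'(x)|\leq C(1+|\Psi_s(x)|).\]
Let $N=1+|\psi(0)|$. Gronwall's inequality in $s$, at $x=0$, gives $\Psi_s(0)=O(N)$. Gronwall's inequality in $x$ then gives $\Psi_s,\Psi_s'=O(N)$. Hence $\psi/4=\Psi_{1/4}-\int_0^{1/4}\Psi_s'\,ds=O(N)$ on $|x|\leq1/4$, and $d^2c'(0)=\psi'(0)=O(N)$.
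\end{proof}

\begin{lemma}\label{liouville}
Let $\psi_1\to x+1$ and $\psi_2\to x+i$ be holomorphic on $|x|<20$. Let $v$ be harmonic on $|x|<22$ with $v\circ\psi_j-v=O(1)$ for $j=1,2$. Then $v-v(0)=O(1)$ on $|x|\leq10$. If both differences converge to constants, every limit of $v-v(0)$ is real linear.
\end{lemma}
\begin{proof}
Let $A=\max_{|x|\leq3}|v-v(0)|$. A bounded number of the maps $\psi_j^{\pm1}$ carries any point of $|x|\leq10$ into $|x|\leq3$. So $|v-v(0)|\leq A+O(1)$ on $|x|\leq10$. If $A\to\infty$, then $(v-v(0))/A$ has a nonconstant doubly periodic harmonic limit, which is impossible. In the last claim the gradient of the limit is doubly periodic, hence constant.
\end{proof}

\subsection{Models}
Let $X=\C^2/\Z^2$, with coordinates $(z,w)$ and $\omega=dz\wedge dw$. \emph{From now on we assume that $F\colon\C^2\to X$ is injective and holomorphic.} Let $f^0\colon\C^2\to\C^2$ be a lift. It is locally biholomorphic.

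Let $\Phi$ be a composition of translations, elements of $\mathrm{GL}_2(\Z)$ and shears $(z,w+P(z))$, where $P$ is a trigonometric polynomial. Such maps normalize the group $\Z^2$ and preserve $\pm\omega$.

\begin{definition}
A \emph{model} is a map $f=A\circ\Phi\circ f^0$ with $A\in\mathrm{GL}_2(\R)$ and $f(0)=0$. It is \emph{integral} if $A$ is the identity. A \emph{coordinate} is a component of a model, and an \emph{integral coordinate} is a component of an integral model.
\end{definition}

The map $A\circ\Phi$ conjugates the translations by the standard vectors $e_1,e_2$ to translations by a basis $\lambda^1,\lambda^2$ of $\Lambda=A\Z^2\subset\R^2$. Put $\ell=\max|\lambda^j|$. Every point of $\R^2$ is within distance $\ell$ of $\Lambda$. Injectivity of $F$ gives
\begin{equation}\label{star}
f(p)-f(q)\notin\Lambda\setminus\{0\}\qquad\text{for all }p,q\in\C^2.
\end{equation}

\begin{lemma}\label{crossing}
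Consider models with $\ell\to0$. Let $\gamma_1,\gamma_2$ be limits of images under $f$ of holomorphic discs. If $\gamma_1(\tau_1)-\gamma_2(\tau_2)\in\R^2$, then $\gamma_1'(\tau_1)$ and $\gamma_2'(\tau_2)$ are linearly dependent over $\C$.
\end{lemma}
\begin{proof}
Otherwise the differences of points of the approximating discs cover a fixed neighborhood of a point of $\R^2$. This contradicts \eqref{star}.
\end{proof}

For $\lambda=(\lambda_1,\lambda_2)\in\R^2$ put $\hat\lambda=\lambda_2-i\lambda_1$. A \emph{net} is a family of holomorphic functions $U_\lambda$, indexed by a closed disc in $\R^2$, such that
\[|U_\lambda-U_\mu-(\hat\lambda-\hat\mu)|\leq|\lambda-\mu|/2\]
and $U_\lambda$ has no zeros for $\lambda\in\Lambda\setminus\{0\}$.

\begin{lemma}\label{net}
Consider a net on a ball or disc with center $p$. Suppose that $|U_\lambda(p)|\leq r$ and $\ell\leq r$, and that the index set contains the disc of radius $20r$ around $\lambda$.

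(1) There is $\mu\in\R^2$ with $|\mu-\lambda|\leq2|U_\lambda(p)|$ and $U_\mu(p)=0$.

(2) We have $|U_\lambda|\leq Cr$ on the concentric ball of half the radius.
\end{lemma}
\begin{proof}
Claim (1) is the contraction principle for $\hat\mu\mapsto\hat\mu-U_\mu(p)$. For (2) choose $\mu,\mu'\in\Lambda\setminus\{0\}$ within $6r$ of $\lambda$ with $|\mu-\mu'|\geq r$. Then $|U_\mu-U_{\mu'}|$ is comparable to $r$. The function $U_\mu/(U_\mu-U_{\mu'})$ omits $0$ and $1$ and is bounded at $p$, so Schottky's theorem applies.
\end{proof}

\subsection{A torus that is holomorphic off a compact part of the image}
Let $\Sigma=\R^2/\Z^2\subset X$.

\begin{proposition}\label{torus}
There are a compact set $K\subset\C^2$, a complex structure on $\Sigma$, and a smooth map $L\colon\Sigma\to X$ homotopic to the inclusion, such that $L$ is holomorphic outside $L^{-1}(F(K))$.
\end{proposition}
\begin{proof}
\emph{A large ball.} Write $F^*\omega=b\,dp_1\wedge dp_2$. Let $p_0$ maximize $(R-|p|)^2|b(p)|$ on $|p|\leq R$, and put $d=R-|p_0|$ and $\mu=|b(p_0)|$. Then $|b|\leq4\mu$ for $|p-p_0|\leq d/2$. Put $r=d/40$ and $K=\{|p-p_0|\leq2r\}$. By the Schwarz lemma $\mu/2\leq|b|\leq2\mu$ on $K$. Since $\mu d^2\geq R^2|b(0)|$, we can choose $R$ so that $\mu r^2>8$. Let $K'=\{|p-p_0|\leq r\}$.

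\emph{A sphere of almost complex structures.} Choose a Hermitian metric on $X$ whose fundamental form $\kappa$ satisfies $\kappa\wedge\kappa=\re\omega\wedge\re\omega$. We take it to be the flat metric, with form $\kappa_0$, outside a compact set. On $K'$ we take its pullback to be $|b|$ times the Euclidean metric. The form $\kappa$ need not be closed. For $\theta\in[0,\pi]$ and $\phi\in\R$ the formula
\[\langle J(\theta,\phi)\,\cdot\,,\cdot\,\rangle=\cos\theta\,\kappa+\sin\theta\,\omega_\phi,\qquad\omega_\phi=\re(e^{-i\phi}\omega),\]
defines an orthogonal almost complex structure $J$. For $\theta=0$ it is the given complex structure, and for $\theta=\pi$ it is the opposite one. We have
\begin{equation}\label{weak}
\omega_\phi(v,Jv)=\sin\theta\,|v|^2.
\end{equation}
For $\theta\leq\pi/2$ we also have $\kappa_0(v,Jv)\geq(c\cos\theta-C\sin\theta)|v|^2$. So for a small $\delta>0$ the closed form $\omega_\phi+\delta\kappa_0$ tames all these structures uniformly. For $\theta\geq\pi/2$ the same is true of $\omega_\phi-\delta\kappa_0$.

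Let $(\vartheta,\phi)$ be spherical coordinates on $S^2$. Choose smooth functions $\alpha,\beta\colon[0,\pi/2]\to[0,\pi/2]$ that vanish near $0$ and equal $\pi/2$ near $\pi/2$, with $\alpha=0$ on $[0,\pi/4]$ and $\beta=\pi/2$ on $[\pi/4,\pi/2]$. Let $\chi\colon X\to[0,1]$ be smooth, supported in $F(K)$ and equal to $1$ on $F(K')$. Put
\[\theta(\vartheta)=(1-\chi)\alpha(\vartheta)+\chi\beta(\vartheta),\qquad\theta(\pi-\vartheta)=\pi-\theta(\vartheta).\]
This gives a family of structures $J(\theta(\vartheta),\phi)$ over $S^2$. Join it to the family of constant structures by a homotopy with parameter $s\in[0,1]$. To do so, use the angle $(1-s)\vartheta+s\theta(\vartheta)$ and a path of normalized metrics that starts at the flat one.

\emph{Existence of a curve.} For a fixed $s$ consider triples consisting of a point of $S^2$, a modulus $\tau$ in the upper half plane, and a pseudoholomorphic map $L\colon(\Sigma,\tau)\to X$. We require that $L$ is homotopic to the inclusion and $L(0)=F(p_0)$. These triples are the zeros of a Fredholm section of index $2+2-4=0$, see \cite[Chapter 3]{MS}.

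The union of these sets over $s$ is compact. Indeed, the taming forms bound the energy of $L$. The energy is at least a constant times that of the linear map, so $\tau$ stays in a compact set. Unbounded gradients would produce a nonconstant pseudoholomorphic sphere \cite[Chapter 4]{MS}, which is impossible since $\pi_2(X)=0$. Noncompactness of $X$ does no harm here, as all structures are constant outside a compact set.

For $s=0$ every solution is affine. Exactly one constant structure of the family makes $\R^2$ a positively oriented complex line, so there is exactly one solution. It is regular. The kernel of $\bar\partial$ consists of constants, which the point condition removes. The cokernel consists of constant $(0,1)$-forms. Variations of $\tau$ give the tangential ones and variations in $S^2$ give the normal ones.

If there were no solution for $s=1$, a small generic perturbation of the section over $0<s<1$ would give a compact one-manifold with exactly one boundary point. So there is a solution $L$ for $s=1$.

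\emph{Its parameter.} Suppose that $\pi/4\leq\vartheta\leq3\pi/4$, so that $\theta=\pi/2$ on $F(K')$. For $\varrho\leq r$ let $a(\varrho)>0$ be the Euclidean area of the part of $F^{-1}\circ L$ in $|p-p_0|\leq\varrho$, and let $l(\varrho)$ be the length of its boundary. A loop of length $l$ bounds a cone of area at most $l^2/4$. By \eqref{weak} and Stokes' theorem, $\frac\mu2a\leq2\mu\,l^2/4$ for almost all $\varrho$. The coarea formula gives $a'\geq l\geq\sqrt a$, so $a(r)\geq r^2/4$. By \eqref{weak} the form $L^*\omega_\phi$ is nonnegative on all of $\Sigma$. Hence
\[1\geq\int_\Sigma L^*\omega_\phi\geq\mu r^2/8>1,\]
a contradiction. Therefore $\theta=0$ outside $F(K)$, or $\theta=\pi$ outside $F(K)$. In the second case we reverse the complex structure of $\Sigma$.
\end{proof}

We fix $L$ and rescale the source so that $K\subset\{|p|<1/2\}$. Lift $L$ to $\tilde L\colon\R^2\to\C^2$ and put $\Pi=[-1,2]^2$. Let $\Pi_0$ be the set of $x\in\Pi$ with $L(x)=F(q(x))$ for some point $q(x)$ with $|q(x)|<1/2$. It is not empty, since $X$ contains no compact curve. The derivative of $q$ is bounded. For a model $f$ put $L_f=A\circ\Phi\circ\tilde L$. Then
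\begin{equation}\label{lift}
L_f(x+e_j)=L_f(x)+\lambda^j,\qquad L_f=f\circ q+\lambda\ \text{ on }\Pi_0,
\end{equation}
where $\lambda\in\Lambda$ is locally constant and $|\lambda|\leq C\ell$. The constant does not depend on the model.

\begin{lemma}\label{maximum}
Let $v$ be smooth on $\Pi$ and holomorphic outside $L^{-1}(F(K))$. Suppose that $|dv|\leq\theta$ on $\Pi_0$, and that $|v(x+e_j)-v(x)-c_j|\leq\theta$ for some constants $c_1,c_2$. Then $\osc_\Pi v\leq C\theta$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence with $v(0)=0$, $\osc_\Pi v=1$ and $\theta\to0$. It has a limit in the interior of $\Pi$ that is holomorphic and is locally constant on $\Pi_0$. So the limit vanishes. Then $v\to0$ on $[0,1]^2$ and $c_j\to0$. Thus $v\to0$ uniformly on $\Pi$, a contradiction.
\end{proof}

Apply this to the components of $L_f$, using \eqref{lift} and Cauchy's estimate on the unit ball $B(0)$. We get
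\begin{equation}\label{small}
\ell+\max_\Pi|L_f|\leq C\max_{B(0)}|f|.
\end{equation}
A component of $L_f$ in an integral model has a nonzero integer period. So there is $c_0>0$ such that every integral coordinate $\varphi$ satisfies
\begin{equation}\label{large}
M_\varphi(t)\geq c_0e^t\qquad(t\geq0).
\end{equation}

\section{Sections of a coordinate of minimal growth}
Put $T=3n$. Let $t_*$ be the infimum of all $t<T$ such that $\nu_\varphi(t)\leq n/(T-t)$ for some integral coordinate $\varphi$. Since $\nu_\varphi\geq1$, we have $2n\leq t_*<T$. Then
\begin{equation}\label{minimal}
\nu_\varphi(t)\geq\frac n{T-t}\qquad\text{for all coordinates $\varphi$ and all }t<t_*.
\end{equation}
Indeed, every coordinate is a limit of multiples of integral coordinates, and the integrated form of \eqref{minimal} passes to limits. Put
\[\nu=\frac n{T-t_*}\geq1,\qquad t_1=t_*-\frac{\sqrt n}\nu\geq n.\]
By the definition of $t_*$ there is an integral coordinate $\xi$ with $\nu_\xi(t_*)\leq(1+o(1))\nu$. Together with \eqref{minimal} this shows that Lemma \ref{wv} applies to $\xi$ at $t_1$. Let $q_1$ be the point it provides.

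The next lemma says that a section controls the whole ball.

\begin{lemma}\label{barrier}
There is a constant $C_0$ with the following property. Let $f=(f_1,f_2)$ be an integral model, let $\varphi=f_2-\beta f_1$ with $\beta\in\R$, and let $t^+\geq t_1+C_0/\nu$. Let $\sigma$ be a holomorphic right inverse of $f_1$ on a domain containing $k+f_1(B(t^+))$ for some integer $k\neq0$. Suppose that the image of $\sigma$ meets $B(t_1)$, and that $\osc(\varphi\circ\sigma)\leq N$ with $N\geq1$. Then
\[M_\varphi(t)\leq CN\Bigl(\frac{t^+-t_1}{t^+-t}\Bigr)^C\qquad(t_1\leq t<t^+).\]
\end{lemma}
\begin{proof}
By \eqref{star} the function $\varphi-\varphi\circ\sigma(f_1+k)-k\beta$ omits $\Z$ on $B(t^+)$. For $|q|=e^t$, inequality \eqref{landau} and Cauchy's estimate give
\[|D\varphi(q)|\leq C\,\frac{N+M_\varphi(t_1)+|\varphi(q)|}{t^+-t}.\]
At a maximum point for $t=t_1$ the left side is at least $\nu M_\varphi(t_1)/2$, by \eqref{radial} and \eqref{minimal}. So $M_\varphi(t_1)\leq N$ if $C_0$ is large. Now integrate the inequality along rays.
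\end{proof}

\begin{proposition}\label{normal}
There are models $f=(\zeta,y)$ such that, for every fixed $x\in\R$,
\[M_\zeta(t_1+x/\nu)\to e^x,\qquad M_y(t_1+x/\nu)=O(1),\]
and such that $f(e^{\tau/\nu}q_1)\to(e^\tau,ie^\tau)$ on $\C$.
\end{proposition}
\begin{proof}
Fix a large number $W$. Until the last paragraph of the proof, constants may depend on $W$. Put
\[Q_\delta=\{(1+\delta)e^{-W}<\re x<(2-\delta)e^{2W},\ |\im x|<(2-\delta)e^{2W}\}.\]
Lemma \ref{wv} gives a right inverse $\sigma_0$ of $\xi$ on $M_\xi(t_1)Q_0$, using the principal logarithm. A \emph{state} consists of an integral model $f$, numbers $M\geq c_0e^n/3$ and $0\leq\delta\leq1/4$, and a right inverse $\sigma$ of $f_1$ on $MQ_\delta$. We require that $\sigma$ takes values in the image of $\sigma_0$, and that
\[|f_1/M-\xi/M_\xi(t_1)|\leq\delta\]
on $B(t_1+(W-\delta)/\nu)$ and on the image of $\sigma$. In particular $\sigma(M/2)\in B(t_1)$. We start with $f_1=\xi$ and $\delta=0$.

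\emph{A shear.} In a given state put $h=f_2\circ\sigma$ and $c(\zeta)=h(\zeta+1)-h(\zeta)$. Put $\beta=\re c(M)$ and $v=M|\im c(M)|$. Subtracting an integer multiple of $f_1$ from $f_2$, we arrange $|\beta|\leq1/2$. By \eqref{star}, Lemma \ref{difference} applies to $h$ on every large disc in $MQ_\delta$.

Let $M^{-1/2}\leq\delta'\leq1/4$. Integrating the inequality of that lemma along segments starting at $M$ gives $|c-\beta|\leq\delta'^{-C}(1+v)/M$ on $MQ_{\delta+\delta'/2}$. Apply Lemma \ref{cousin} to $h(\zeta)-\beta\zeta$, and replace $f_2$ by $f_2-P(f_1)+P(0)$. Then $\varphi=f_2-\beta f_1$ has oscillation at most $\delta'^{-C}(1+v)$ on $\sigma(MQ_{\delta+\delta'})$. Lemma \ref{barrier} with $k=\lceil Me^{2W}\rceil$ gives
\begin{equation}\label{sheared}
|\varphi|\leq\delta'^{-C}(1+v)\quad\text{on }B\bigl(t_1+(W-\delta-\delta')/\nu\bigr)\cup\sigma(MQ_{\delta+\delta'}).
\end{equation}

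\emph{Reduction.} Suppose that $v\leq e^{n/4}$, and put $M'=|\beta|M\leq M/2$. From \eqref{sheared} with $\delta'=1/4$ and \eqref{large} for $f_2$ we get $M'\geq c_0e^n/3$. Now use instead the shear that belongs to $\delta'=M'^{-\gamma}$. Here $\gamma>0$ is fixed and so small that the bound in \eqref{sheared} is at most $M'^{1/2}$. On the set in \eqref{sheared} we then have
\[|\pm f_2/M'-f_1/M|\leq M'^{-1/2}\ll\delta'.\]
By Rouch\'e's theorem, $\sigma$ can be reparametrized as a right inverse of $\pm f_2$ on $M'Q_{\delta+2\delta'}$. So $(\pm f_2,f_1)$, $M'$ and $\delta+2\delta'$ form a new state.

At each step $M$ is at least halved. Hence the total increase of $\delta$ is $O(e^{-\gamma n})$, and the process ends in a state with $\delta\to0$ and $v>e^{n/4}$.

\emph{The final state.} Apply the shear with $\delta'=1/4$, and put $\zeta=f_1/M$ and $y=\pm\varphi/v$, where the sign is that of $\im c(M)$. This model is bounded on $B(t_1+(W-1)/\nu)$. So $\ell\to0$, by \eqref{small} and the Schwarz lemma. Along $e^{\tau/\nu}q_1$ the model converges, for $\re\tau<W-1$, to a curve with first component $e^\tau$. Let $S(\tau)$ be the slope $dy/d\zeta$ of this curve. We have $y\circ\sigma(M+1)-y\circ\sigma(M)=i/M$, and $(y\circ\sigma)''=O(M^{-2})$ near $M$. Thus $S(0)=i$.

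The function $S$ takes no real value. Otherwise it is nonconstant and takes a real value at a noncritical point. There the curve is a graph $y=k(\zeta)$ with $k'(\zeta_0)\in\R$ and $k''(\zeta_0)\neq0$. For small real $s\neq0$ the equation $k(\zeta+s)-k(\zeta)=sk'(\zeta_0)$ has a solution near $\zeta_0$, and $k'(\zeta+s)\neq k'(\zeta)$ there. This contradicts Lemma \ref{crossing}.

So $\im S>0$, and by the Schwarz--Pick lemma $S\to i$ as $W\to\infty$. Let $W\to\infty$ slowly. Then the claims on $\zeta$ hold, and $y(e^{\tau/\nu}q_1)-y(q_1)\to ie^\tau-i$. Apply Lemma \ref{barrier} with $N=O(v)$ to the part of this curve over a large fixed rectangle in the right half plane. It shows that $M_y(t_1+x/\nu)=O(1)$ for every fixed $x$. For $x<0$, \eqref{minimal} gives $M_y(t_1+x/\nu)\lesssim e^{x/2}$. Letting $\re\tau\to-\infty$ we conclude that $y(q_1)\to i$.
\end{proof}

\section{Sections of the transverse function}
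We keep the models of Proposition \ref{normal}. By \eqref{small} we have $\ell=O(e^{-n})$ and $L_f\to0$ on $\Pi$. Reparametrize the curve of that proposition as $\sigma(g)=e^{(g+o(1))/\nu}q_1$, so that
\[f(\sigma(g))=(e^g,h(g)),\qquad h(g)\to ie^g.\]
We first construct the analogue of the function $u$ on the tube in the Introduction. Functions of $(\zeta,y)$ are regarded both as functions on the target and, through $f$, on the source.

\begin{proposition}\label{slow}
There are polynomials $H$ with $H(0)=0$ and $H(\zeta)\to i\zeta$ such that $u=y-H(\zeta)$ has the following properties.

(1) $\ell\lesssim M_u(0)$, and $u\circ L_f=O(M_u(0))$ on $\Pi$.

(2) $M_u(t_1)\to0$.

(3) If $0\leq t_1-t\lesssim1/\nu$, then $u\circ\sigma=u_0+o(M_u(t))$ locally uniformly, where $u_0$ is a constant with $|u_0|\leq M_u(t)$.
\end{proposition}
\begin{proof}
Put $\Delta(g)=h(g+2\pi i)-h(g)$, so that $\Delta\to0$. By \eqref{star} the functions
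\[U_\lambda(g)=h(g+2\pi i)+\lambda_2-h\bigl(g+\log(1+\lambda_1e^{-g})\bigr),\qquad|\lambda|^2\leq|\Delta(0)|+\ell,\]
form a net on every fixed disc, and $U_\lambda=\Delta+\hat\lambda+o(|\lambda|)$. Lemma \ref{net}(1) gives $\lambda=O(\Delta(0))$ with $U_\lambda(0)=0$. Then $U_\lambda=O(\ell)$ by Lemma \ref{net}(2). With $\epsilon=|\Delta(0)|+n\ell$ we obtain $\Delta=\Delta(0)+o(\epsilon)$ and $\Delta'=o(\epsilon)$.

Apply Lemma \ref{cousin}, rescaled to the period $2\pi i$, to $h'$ on slowly growing squares. This gives
\[h'(g)=P_+(e^g)+P_-(e^{-g})+o(\epsilon)\]
with polynomials $P_\pm$ and $P_+(0)=0$. Clearly $P_+(\zeta)\to i\zeta$. Define $H$ by $\zeta H'=P_+$ and $H(0)=0$. For bounded $\zeta$ and $\lambda$ we have
\begin{equation}\label{shift}
u(\zeta+\lambda_1,y+\lambda_2)=u(\zeta,y)+\hat\lambda+o(|\lambda|).
\end{equation}

(1) By \eqref{lift} and \eqref{shift}, Lemma \ref{maximum} applies to $u\circ L_f$ with $c_j=\hat\lambda^j$ and $\theta=O(M_u(0))+o(\ell)$. The oscillation of $u\circ L_f$ is at least $\ell-o(\ell)$. Both claims follow.

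(2) Otherwise take a maximum point $q$ of $u$ on $B(t_1)$. Along $e^{\tau/\nu}q$ the functions $\zeta$ and $u$ converge to entire functions $a$ and $b$. We have $b(0)\neq0$. By \eqref{minimal} for $\zeta$ and $y$, the function $b$ tends to $0$ as $\re\tau\to-\infty$. So $b$ is not constant, and there is a point where $b'\neq0$ and $a+\im b\neq0$. At this point the real translate of the curve $(a,ia+b)$ by $(\im b,-\re b)$ meets the curve $(e^g,ie^g)$ transversally. This contradicts Lemma \ref{crossing}.

(3) Put $\eta=M_u(t)$. There is a fixed left half plane whose compact subsets are eventually mapped into $B(t)$ by $\sigma$. There $|u\circ\sigma|\leq\eta$, and so $|\Delta|\leq2\eta$. Also $n\ell\ll\eta$ by (1). Thus $\epsilon\lesssim\eta$ and $(u\circ\sigma)'=P_-(e^{-g})+o(\eta)$. Hence $P_-(e^{-g})=O(\eta)$ on a fixed vertical line in the half plane. By the maximum principle the same bound holds to the right of this line. So every limit of $u\circ\sigma/\eta$ is entire, has bounded derivative, and is bounded by $1$ on a half plane. It is therefore a constant.
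\end{proof}

\begin{definition}\label{logdef}
A \emph{logarithmic section} is a holomorphic map $\sigma'$ from a disc $\mathcal D=\{|g-g_0|<3N\}$, $N\geq1$, to $B(t_1)$, together with numbers $|a_0|\leq2$, $\eta>0$ and $t\leq t_1$ with $t\to\infty$, such that:

(1) $\zeta(\sigma'(g))=a_0+e^g$ on $\mathcal D$.

(2) $\zeta=a_0+e^G$ on $B(t)$, where $G$ is holomorphic and $|G-g_0|\leq N$.

(3) $u=O(\eta)$ on $B(t)\cup\sigma'(\mathcal D)$, and $\inf_{\mathcal D}|e^g|\gg\eta$.
\end{definition}

The rest of this section proves the following.

\begin{proposition}\label{logexists}
A logarithmic section exists.
\end{proposition}

Let $m\to\infty$ so slowly that $m^4\ll n$ and that the following hold uniformly for $t_1-m^2/\nu\leq t\leq t_1$:
\begin{equation}\label{zone}
\begin{gathered}
M_\zeta(t+x/\nu)=(1+o(1))e^{x-\nu(t_1-t)}\ \text{ for fixed }x,\qquad M_u(t)\ll M_\zeta(t),\\
u\circ\sigma=u_0+o(M_u(t))\ \text{ on }|g|\leq2m^2,\ \text{ with }|u_0|\leq M_u(t).
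\end{gathered}
\end{equation}
Let $t_u$ be the infimum of all $t<t_1$ with $\nu_u(t)\leq m/(t_1-t)$. Put
\[\nu'=\frac m{t_1-t_u}\geq1,\qquad t_2=t_u-\frac{\sqrt m}{\nu'}\geq t_1-\frac{2m}{\nu'},\qquad\eta=M_u(t_2).\]
Integrate $\nu_u(t)\geq m/(t_1-t)$ from $t_1-2m$ to $t_2$ and use Proposition \ref{slow}(1). This gives
\begin{equation}\label{fine}
\eta\gg\ell\,\nu'^{\,m}.
\end{equation}

Lemma \ref{wv} applies to $u$ at $t_2$, with $\nu'$ in place of $\nu$. We use $x=u/\eta$ and $\zeta$ as coordinates on the target. The image under $f$ of the section given by that lemma is a graph $\zeta=a(x)$. Here $x$ runs over growing compact subsets of the universal cover of $\C^*$. The point over $x$ comes from $B(t_2+(\log|x|+o(1))/\nu')\subset B(t_1)$. In particular $|a|\leq2$.

For $\lambda=O(\eta)$, the translate of the graph by $-\lambda$ is again a graph, by \eqref{shift}. It belongs to the function
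\[a_\lambda=a\circ\psi_\lambda-\lambda_1,\qquad\psi_\lambda(x)=x+(\hat\lambda+o(|\lambda|))/\eta.\]
The derivative of $\eta\psi_\lambda-\hat\lambda$ with respect to $\lambda$ tends to $0$. By \eqref{star} these graphs are pairwise disjoint for $\lambda\in\Lambda$, and for $\lambda\in\Lambda\setminus\{0\}$ they miss $f(\C^2)$. Moreover
\begin{equation}\label{cocycle}
a_{\lambda+\mu}-a_\mu=(1+o(1))\,(a_\lambda-a)\circ\psi_\mu.
\end{equation}
To see this, let $d$ be the left side at $x$, and translate the two points over $x$ by $\mu$. They land on the graphs of $a_\lambda$ and $a$, the second one over $\psi_\mu(x)$. Their $\zeta$-coordinates still differ by $d$. Their $x$-coordinates differ by $o(d)$, because $H''\to0$. Since $a_\lambda'=O(1)$, we get \eqref{cocycle}.

Let $0<s\leq1/100$ be fixed or tend to $0$ slowly. Choose $\mu^1,\mu^2\in\Lambda$ with $\hat\mu^1=(s+o(s))\eta$ and $\hat\mu^2=(is+o(s))\eta$. Put $\psi_j=\psi_{\mu^j}$ and $E_j=a_{\mu^j}-a$. Let $E$ be that one of $E_1,E_2$ which has the larger modulus at $x=1$. Put
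\[p=\log|E|,\qquad D_j=p\circ\psi_j-p.\]
These functions are harmonic. We consider them on $|x|\geq1/4$ if $s$ is fixed, and on the whole cover if $s\to0$.

\begin{lemma}\label{gaps}
The following hold locally uniformly.

(1) $E_j=O(E)$, and $D_j=\log|Y_j|+O(1)$ with functions $Y_j$ that omit $0$ and $1$.

(2) The supremum of $|E|$ on any disc of radius $22s$ is $\gtrsim s\eta$.
\end{lemma}
\begin{proof}
(1) For three distinct lattice vectors the ratio $(a_\lambda-a_\mu)/(a_{\lambda'}-a_\mu)$ omits $0$ and $1$. By Schottky's theorem it is locally bounded if it is bounded at $x=1$. This gives $E_j=O(E)$.

By symmetry we may assume $E=E_1$. We use \eqref{cocycle}. For $D_1$ take $Y_1=(a_{2\mu^1}-a_{\mu^1})/(a-a_{\mu^1})$. One of $a-a_{\mu^2}$ and $a_{\mu^1}-a_{\mu^2}$ is comparable to $E$ at $x=1$, and hence locally uniformly. For $Y_2$ divide $a_{\mu^1+\mu^2}-a_{\mu^2}$ by that one.

(2) Otherwise rescale the disc and apply Lemma \ref{liouville} to $a/(s\eta)$. Its differences $(E_j+\mu^j_1)/(s\eta)$ tend to $0$ and $-1$. We obtain a complex linear function with the values $0$ at $1$ and $-1$ at $i$, which is impossible.
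\end{proof}

There are now two cases. Either $D_1(1)$ and $D_2(1)$ are bounded along a subsequence for some fixed $s$, or $\max_j|D_j(1)|\to\infty$ for every fixed $s$.

\subsection{Sections with comparable gaps}
Suppose that $s$ is fixed and that $D_1(1),D_2(1)$ are bounded. By Schottky's theorem $D_1$ and $D_2$ are locally bounded. By Lemma \ref{liouville} the function $p-p(1)$ is locally bounded on $|x|\geq1/2$. Put $\rho=|E(1)|$ and $a_0=a(1)$. Lemma \ref{gaps}(2) gives $\rho\gtrsim\eta$. Then Lemma \ref{liouville} gives $a-a_0=O(\rho)$ locally on $|x|\geq1/2$.

Put $t_3=t_2+2/\nu'$, so that $|u/\eta|<8$ on $B(t_3)$. Take $\lambda\in\Lambda$ with $\hat\lambda/\eta\to20$, and let $\mu\in\{\mu^1,\mu^2\}$ be the vector that belongs to $E$. With the principal branch of $a$, put $b_1=a_\lambda(u/\eta)$ and $b_2=a_{\lambda+\mu}(u/\eta)$. On $B(t_3)$ we have
\begin{equation}\label{two}
b_j=a_0+O(\rho),\qquad|b_2-b_1|\gtrsim\rho,\qquad Y=\frac{\zeta-b_1}{b_2-b_1}\ \text{ omits $0$ and $1$}.
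\end{equation}

\begin{lemma}\label{deep}
There is $t_4<t_3$ such that $M_\zeta(t_4)\gg\rho+|a_0|$, and $(t_3-t)\nu_\zeta(t)\to\infty$ uniformly for $t\leq t_4$.
\end{lemma}
\begin{proof}
By \eqref{minimal} the second claim holds as soon as $n(t_3-t_4)/(T-t_4)\to\infty$. Put $\nu''=n/(T-t_2)$.

Suppose first that $\nu''\gg\nu'$, and take $t_4=t_2+1/\nu'$. The second claim is then clear. By \eqref{minimal},
\[\eta\lesssim M_\zeta(t_2)+M_y(t_2)\ll M_\zeta(t_4)+M_y(t_4)\lesssim M_\zeta(t_4)+\eta.\]
So $\eta\ll M_\zeta(t_4)$. Hence $\rho+|a_0|\lesssim\eta+M_\zeta(t_2+1/(2\nu'))\ll M_\zeta(t_4)$.

Now suppose that $\nu''\lesssim\nu'$. Then $n/\nu'\lesssim T-t_2\leq2n/\nu+2m/\nu'$. So $\nu\lesssim\nu'$ and $t_1-t_2\lesssim m/\nu$. Thus \eqref{zone} holds at $t_2$. In particular $M=M_\zeta(t_2)\gg\eta$, and $a/M$ has a limit on $|x-1|<1/2$.

We claim that this limit is zero. Suppose it does not vanish at $x_0$. Choose $\lambda\in\Lambda\setminus\{0\}$ with $\hat\lambda=u_0-\eta x_0+o(\eta)$. Translate the point of the graph over $x$ by $\lambda$, and compare it with $f(\sigma(\log(a(x)+\lambda_1)))$. The two points have the same $\zeta$. By \eqref{shift} and \eqref{zone} their values of $u$ differ by $\eta(x-x_0+o(1))$. By Rouch\'e's theorem the points coincide for some $x$, contrary to \eqref{star}.

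Therefore $\rho+|a_0|\ll M$. Take $t_4=t_2-W/\nu$, with $W\to\infty$ slowly.
\end{proof}

Choose $t_5<t_4$ with $M_\zeta(t_5)=(\rho+|a_0|)/3$, and let $q$ be a maximum point. Suppose that $a_0=O(\rho)$. Then $Y(q)$ is bounded. By Schottky's theorem $\zeta(e^\tau q)=O(\rho)$ for $|\tau|\leq(t_3-t_5)/2$. With \eqref{radial} this gives $(t_3-t_5)\nu_\zeta(t_5)=O(1)$, contrary to Lemma \ref{deep}. Hence $|a_0|\gg\rho$.

It follows from \eqref{two} that $Y\to\infty$ uniformly on $B(t_5)$. Put
\[t_6=t_3-\min\{1,(t_3-t_5)/2\}.\]
The points of $B(t_6)$ are at bounded hyperbolic distance from $B(t_5)$ inside $B(t_3)$. So $Y\to\infty$ on $B(t_6)$ as well, that is,
\[|\zeta-a_0|\gg\rho\gtrsim\eta\qquad\text{on }B(t_6).\]
Let $G_1=\log(1-\zeta/a_0)$ on $B(t_6)$, with $G_1(0)=0$. Put $t=\max\{t_5,n/2\}$ and $N_1=M_{G_1}(t)$. Then $N_1\geq\log(4/3)>1/4$.

There is a point $q'$ with $|q'|=e^t$ and $(t_6-t)|DG_1(q')|\gg N_1$. If $t=t_5$, then $N_1\leq1$, and $q'=q$ will do by Lemma \ref{deep}. If $t=n/2$, then $t_6-t\to\infty$, and we take a maximum point of $G_1$.

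So the functions $\tau\mapsto G_1(e^{(t_6-t)\tau}q')/N_1$ on the unit disc do not form a normal family. By the islands theorem, $G_1$ has a right inverse with values in $B(t_6)$ on the disc of radius $45N_1$ around $100jN_1i$, for some $j\in\{0,1,2\}$. Choose an integer $k$ with $|2\pi k-100jN_1|\leq\pi$, and put
\[G=G_1+\log(-a_0)+2\pi ik,\qquad g_0=\log(-a_0)+100jN_1i,\qquad N=15N_1.\]
The right inverse, with its variable shifted by $\log(-a_0)$, is a logarithmic section.

\subsection{Sections with exponential gaps}
Suppose that $\max_j|D_j(1)|\to\infty$ for every fixed $s$. Let $s\to0$ so slowly that still $A=\max_j|D_j(1)|\to\infty$. The functions $Y_j$ are now defined on discs that exhaust the plane of $\log x$. So Landau's inequality gives $D_j=D_j(1)+o(A)$. Apply Lemma \ref{liouville} to $p/A$ on discs of radius $22s$. It shows that the gradient of $p$ is $A/s$ times a vector field that converges to a nonzero constant.

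Thus there are $\kappa\gg1/s$, $p_0\in\R$ and a rotated variable $\tilde x=e^{i\theta}x$ such that
\[p=p_0+\kappa(\re\tilde x+o(1)).\]
We work on one sheet over $\im\tilde x>0$, and write $a$, $a_\lambda$ and $\psi_\lambda$ in the variable $\tilde x$. Since $\re\tilde x$ can be arbitrarily negative, Lemma \ref{gaps}(2) gives
\begin{equation}\label{high}
(p_0-\log\eta)/\kappa\to+\infty.
\end{equation}

\begin{lemma}\label{exponential}
There are $|a_0|\leq2$ and $\theta_0\in\R$ such that $a=a_0+e^\gamma$ with $\gamma=p_0+i\theta_0+\kappa(\tilde x+o(1))$.
\end{lemma}
\begin{proof}
By Lemma \ref{liouville} and Cauchy's estimate, $\log|a'|\leq p_0+\kappa(\re\tilde x+o(1))$. Put $a_0=a(i-W)$, with $W\to\infty$ slowly. Integration gives the same upper bound for $\log|a-a_0|$.

Choose $\lambda\in\Lambda$ with $\psi_\lambda\to\tilde x-1$. By \eqref{high},
\[\log|a_\lambda-a_0|\leq p_0+\kappa(\re\tilde x-1+o(1)).\]
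The function $(\log|a-a_\lambda|-p_0)/\kappa-\re\tilde x$ is harmonic and at most $o(1)$. We have $E=a\circ\psi_j-a+O(\eta)$ for one $j$. So the function is at least $-o(1)$ at $i$ or at $\psi_j(i)$. By Harnack's inequality it tends to $0$. Hence $a-a_0=(1+o(1))(a-a_\lambda)$, and the claim follows.
\end{proof}

On $B(t_2)$ we regard $\tilde x=e^{i\theta}u/\eta$ as a function, of modulus at most $1$. Choose $\lambda'\in\Lambda$ with $\psi_{\lambda'}\to\tilde x-10+10i$, and put $b=a_{\lambda'}(\tilde x)$. Then $|b-a_0|\leq e^{p_0-8\kappa}$, and $\zeta-b$ has no zeros on $B(t_2)$.

Define $\lambda^0\in\R^2$ by $e^{i\theta}\hat\lambda^0=10i\eta$. For $|\lambda-\lambda^0|\leq\eta$ put
\[U_\lambda=\frac{\eta e^{-i\theta}}\kappa\bigl(\log(a_\lambda(\tilde x)-b)-\log(\zeta-b)\bigr).\]
The first logarithm is the branch $\gamma\circ\psi_\lambda+o(1)$. By \eqref{high} and $\gamma'=(1+o(1))\kappa$, the derivative of $U_\lambda-\hat\lambda$ with respect to $\lambda$ tends to $0$. So the $U_\lambda$ form a net on $B(t_2)$.

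Let $q_0\in B(t_2-1/\nu')$ be the point of the section over $\tilde x=i/4$. At $q_0$ both logarithms in $U_{\lambda^0}$ have real part $p_0+o(\kappa)$. So we can choose the branch of the second one such that $U_{\lambda^0}(q_0)=o(\eta)$. Lemma \ref{net}(1) gives $\lambda=\lambda^0+o(\eta)$ with $U_\lambda(q_0)=0$.

Every point of $B(t_2-1/\nu')$ is reached from $q_0$ in $O(1+\log\nu')$ steps, each of length at most half the distance to the boundary of $B(t_2)$. Apply Lemma \ref{net}(2) at each step. By \eqref{fine} its hypotheses stay satisfied, and we get
\[|U_\lambda|\lesssim\ell\,\nu'^{\,C}\ll\eta\qquad\text{on }B(t_2-1/\nu').\]
On this ball, therefore, $\log(\zeta-b)=\gamma(10i)+\kappa(\tilde x+o(1))$. In particular $|\zeta-b|\gg|b-a_0|$. So $\zeta=a_0+e^G$, where $G$ has the same expansion.

Put $t=t_2-1/\nu'$, $g_0=\gamma(10i)$ and $N=2\kappa$. By Lemma \ref{exponential}, $\gamma$ has an inverse on $|g-g_0|<3N$ with values in $|\tilde x-10i|<7$. Composing it with the section of $u$, we get a logarithmic section, by \eqref{high}. This completes the proof of Proposition \ref{logexists}.

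\section{Proof of the Main Theorem}
Take a logarithmic section, with the notation of Definition \ref{logdef}. Since $t\to\infty$, Proposition \ref{slow}(1) gives $\ell\ll\eta$ and $u\circ L_f=O(\eta)$ on $\Pi$. Two lemmas carry the function $G$ over to the torus.

\begin{lemma}\label{extend}
There is a continuous $\tilde G$ on $\Pi$ with $\zeta\circ L_f=a_0+e^{\tilde G}$ and $\tilde G=G(0)+o(N)$. There are integers $k_1,k_2$ with $\tilde G(x+e_j)-\tilde G(x)=2\pi ik_j+o(1)$.
\end{lemma}
\begin{proof}
The function
\[Z=\zeta\circ L_f-a_0-(\lambda^1_1z+\lambda^2_1w)\circ\tilde L\]
descends to $\Sigma$. On $\Pi$ it differs from $\zeta\circ L_f-a_0$ by $O(\ell)$. By \eqref{lift}, $Z=(1+o(1))e^{G\circ q}$ on $\Pi_0$. So all zeros of $Z$ lie where $Z$ is holomorphic, and they are isolated with positive index. The indices of a function on a closed surface add up to zero. Hence $Z$ has no zeros.

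Cauchy's estimate gives $dG=O(Ne^{-t})$ on $B(0)$. So $d\log Z=o(N)$ on $\Pi_0$. The function $\log Z$ has periods $2\pi ik_j$. By Lemma \ref{maximum} a branch of it equals $G(0)+o(N)$ on $\Pi$. In particular $|Z|\gg\eta$, and we can take $\tilde G=\log Z+o(1)$.
\end{proof}

\begin{lemma}\label{winding}
We have $k_1=k_2=0$ for large $n$.
\end{lemma}
\begin{proof}
Otherwise let $V=\alpha\zeta+\beta y$ be the linear form with $V(\lambda^j)=k_j$. Its coefficients are real, and $|\alpha+i\beta|\geq1/\ell$. Put $W=V\circ L_f-V(a_0,H(a_0))$. Since $y=H(\zeta)+u$, on $\Pi$ we have
\[W=(1+o(1))(\alpha+i\beta)e^{\tilde G}.\]
From $|\tilde G-g_0|\leq2N$ we get $|e^{\tilde G}|\gg e^N\eta$, so $|W|\gg e^N$. Choose a branch of $\log W$ with imaginary part $O(N)$. Then $|\log W|\ll|W|$. By Rouch\'e's theorem the equation
\[e^\Xi+\frac\Xi{2\pi i}=W\]
has a unique solution $\Xi$ within distance $1$ of $\log W$. It is smooth, and $\Xi=\log W+o(1)$.

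Now $W(x+e_j)=W(x)+k_j$. So uniqueness gives $\Xi(x+e_j)=\Xi(x)+2\pi ik_j$, and $\Xi-2\pi iW$ descends to $\Sigma$. Since $\Phi$ preserves $\pm\omega$, there is a linear form $V'$ with $d(V'\circ L_f)\wedge dW=L^*\omega$. By Stokes' theorem,
\[2\pi i\int_\Sigma L^*\omega=\int_\Sigma d(V'\circ L_f)\wedge d\Xi=\int_\Sigma\frac{L^*\omega}{e^\Xi+1/(2\pi i)}.\]
The left side has modulus $2\pi$. The right side tends to $0$, because $L$ is fixed and $e^\Xi\to\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Write $h=y\circ\sigma'$. Then $h(g)=H(a_0+e^g)+O(\eta)$ on $\mathcal D$. Hence $e^{-g}h'(g)=i+o(1)$ on $|g-g_0|\leq5N/2$. Choose $\rho$ with $\eta\ll\rho\ll\inf_{\mathcal D}|e^g|$. For $|g-g_0|\leq2N$ and $|\lambda|\leq\rho$ put
\[U_\lambda(g,y)=y+\lambda_2-h\bigl(g+\log(1+\lambda_1e^{-g})\bigr).\]
Then $U_\lambda-U_\mu=\hat\lambda-\hat\mu+o(|\lambda-\mu|)$.

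Let $k$ be an integer with $2\pi|k|\leq N$. By \eqref{star} the functions $U_{\lambda,k}=U_\lambda(G+2\pi ik,y)$ form a net on $B(t)$, and $U_{0,k}=O(\eta)$. Apply Lemma \ref{net}(2) and Cauchy's estimate. Since $t\to\infty$, we get
\begin{equation}\label{flat}
|dU_{\lambda,k}|\leq o(1)\,(\ell+|U_{\lambda,k}|)\qquad\text{on }B(0),
\end{equation}
uniformly in $k$ and in $\lambda=O(\eta)$.

On $\Pi$ put $v=U_\lambda(\tilde G,y\circ L_f)$. As in Lemma \ref{net}(1), we choose $\lambda=O(\eta)$ in $\R^2$ such that $v(0)=0$. The function $v$ is holomorphic outside $L^{-1}(F(K))$.

By \eqref{lift} and Lemma \ref{extend}, locally on $\Pi_0$ we have $v=U_{\lambda+\mu,k}\circ q$ with $\mu=O(\ell)$ and $k=o(N)$. So \eqref{flat} gives $|dv|=o(\ell+\max_\Pi|v|)$ on $\Pi_0$. By Lemma \ref{winding},
\[\tilde G(x+e_j)=\tilde G(x)+\log\bigl(1+\lambda^j_1e^{-\tilde G(x)}\bigr),\]
and therefore
\[v(x+e_j)-v(x)=(U_{\lambda+\lambda^j}-U_\lambda)\bigl(\tilde G(x),y\circ L_f(x)\bigr)=\hat\lambda^j+o(\ell).\]
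Lemma \ref{maximum} now gives $\max_\Pi|v|=o(\ell+\max_\Pi|v|)$, that is, $v=o(\ell)$. But one of the two differences above has modulus $(1+o(1))\ell$. This contradiction shows that $F$ does not exist.

Finally, two intersecting lines can be moved to the axes by an affine map, and two parallel lines are excluded by Picard's theorem. So a Fatou--Bieberbach domain in $\C^2$ omits at most one line.
\end{proof}

\end{document}
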